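\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\allowdisplaybreaks

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\title[Shifted convolutions for coprime levels]{The shifted convolution L-function for Maass forms of coprime levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shifted convolution sums, Maass forms, level aspect, subconvexity, Pl\"ucker relation}
\subjclass[2020]{Primary 11F30, 11F72; Secondary 11F66, 11F70, 11M41}

\begin{document}

\begin{abstract}
Let $\Phi_1,\Phi_2$ be Maass newforms of coprime levels $N_1>N_2$, with Hecke eigenvalues $C_1(n),C_2(n)$. Selberg's spectral method detects cancellation in
$$\sum_{n\le x}C_1(n)\overline{C_2(n+h)}$$
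only when $x$ exceeds $N_1N_2$, the square root of the Rankin--Selberg conductor. We break this barrier for individual shifts $h$. A power of $x$ is saved as soon as
$$x>\max\big(N_1,\;N_1^{\frac12}N_2,\;|h|\big)^{1+\varepsilon}.$$
For two levels of size $N$ the threshold drops from $N^2$ to $N^{3/2}$, and for $N_2\le N_1^{1/2}$ it does not depend on $N_2$ at all. For smoothed sums, the bound holds even for the $\ell^2$-norm over all newforms $\Phi_1$ of given level and nebentypus and bounded spectral parameter. We deduce a subconvex bound in the level aspect for the shifted convolution L-function.
\end{abstract}

\maketitle

\section{\large\bf Introduction}

Let $c_f(n),c_g(n)$ be the Fourier coefficients of two cusp forms $f,g$ on congruence subgroups, normalized to be bounded in mean square. The method of Rankin and Selberg measures the correlation of these sequences by integrating $f\overline g$ against an Eisenstein series. In 1965 Selberg \cite{Se65} showed that a Poincar\'e series gives similar access to the shifted convolution sums
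\begin{equation}\label{SCS}
\sum_{n\le x}c_f(n)\overline{c_g(n+h)}.
\end{equation}
Good \cite{Go83} proved the bound $x^{\frac23+\varepsilon}$ for holomorphic forms, and Jutila \cite{Ju96} proved it when $f=g$ is a Maass form. The spectral structure of these sums and their Dirichlet series was developed by Blomer and Harcos \cite{BH08} and by Hoffstein and Hulse \cite{HH16}. Goldfeld, Hinkle and Hoffstein \cite{GHH} studied the meromorphic continuation and growth of the shifted convolution L-function of two different Maass forms of level one.

In applications the levels of $f$ and $g$ often vary. The first question is then how long the sum (\ref{SCS}) must be before a power of $x$ can be saved. Estimates which keep track of the levels are a main ingredient in the work of Harcos and Michel \cite{HaM06}, Holowinsky and Munshi \cite{HoM12}, Ye \cite{Ye14} and Raju \cite{Ra18} on subconvexity. See also \cite{KMV02}, \cite{Bl04}.

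There is a natural barrier. If the levels $N_1,N_2$ are coprime, then $f\overline g$ lives on $X_0(N_1N_2)$, whose volume is about $N_1N_2$. A smoothed version of (\ref{SCS}) is an integral of $f\overline g$ over a closed horocycle of length $x$. The spectral method works by showing that this horocycle is equidistributed, and a curve much shorter than the volume misses most of the surface. So the method needs
\begin{equation}\label{Barrier}
x>N_1N_2.
\end{equation}

For $h=0$, condition (\ref{Barrier}) corresponds to the convexity bound for $L(s,f\otimes\overline g)$, whose conductor is $(N_1N_2)^2$. That bound has been improved by moments and amplification in \cite{KMV02}, \cite{HaM06}, \cite{MV10}, \cite{HoM12}, \cite{Ye14}, and in great generality by Hu, Michel and Nelson \cite{HMN}. These arguments use the Euler product or the functional equation of the Rankin--Selberg L-function, and neither is available when $h\ne0$. Sieve methods \cite{Ho09} apply to short shifted sums, but they save only a power of a logarithm. We know of no earlier power saving for a fixed $h\neq0$ and general newforms in the range $x\le N_1N_2$.

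In this paper we obtain such a saving well below (\ref{Barrier}). To state it we need some definitions.

\begin{definition}{\bf (The newforms $\Phi_1,\Phi_2$)}
Fix $R\ge1$. Let $N_1>N_2\ge1$ be coprime integers. For $j=1,2$, let
$$\Phi_j(z)=\sum_{m\ne0}C_j(m)\,y^{\frac12}K_{i\mathfrak r_j}(2\pi|m|y)\,e^{2\pi imx}$$
be a Maass cuspidal newform of level $N_j$ and nebentypus $\chi_j$, with $C_j(1)=1$ and $|\mathfrak r_j|\le R$. Thus $C_j(-m)=\pm C_j(m)$, and we put $C_j(0)=0$. Let $\mathcal F$ be the set of all such $\Phi_1$ for the given $N_1$ and $\chi_1$.
\end{definition}

\begin{definition}{\bf (The two thresholds)}
For $h\in\mathbb Z$ put
$$\mathcal Q:=\max\big(N_1N_2,\,|h|\big),\qquad \mathcal N:=\max\big(N_1,\;N_1^{\frac12}N_2,\;|h|\big).$$
Then $\mathcal N\le\mathcal Q$. If $|h|\le N_1$, then $\mathcal Q/\mathcal N=\min(N_2,N_1^{1/2})$.
\end{definition}

\begin{definition}{\bf (The constants $\theta,\beta,\eta$)}
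Let $0\le\theta\le\frac7{64}$ be such that every nonzero Laplace eigenvalue of every congruence subgroup of ${\rm SL}(2,\mathbb Z)$ is at least $\frac14-\theta^2$. Put
$$\beta:=\tfrac12-\theta,\qquad \eta:=\frac{\beta}{2+2\beta}.$$
By Kim and Sarnak {\rm\cite[Appendix 2]{Ki03}} we may take $\theta=\frac7{64}$, which gives $\eta=\frac{25}{178}$. Selberg's eigenvalue conjecture gives $\eta=\frac16$.
\end{definition}

Throughout, implied constants depend at most on $\varepsilon$ and $R$. For a smooth function $w$ supported in $[1,2]$, write
$$S_h(X,w;\Phi_1,\Phi_2):=\sum_{n}C_1(n)\overline{C_2(n+h)}\,w\Big(\frac nX\Big).$$
We abbreviate ``shifted convolution sums'' to SCS. The following is our main result.

\begin{theorem}\label{MainTheorem}{\bf (Upper bound for smoothed SCS)}
There is an absolute constant $A$ such that, for all $h\in\mathbb Z$ and $X\ge2\mathcal N$,
$$\bigg(\sum_{\Phi_1\in\mathcal F}\big|S_h(X,w;\Phi_1,\Phi_2)\big|^2\bigg)^{\frac12}\;\ll\;\|w\|_{C^A}\,X^{1+\varepsilon}\Big(\frac{\mathcal N}{X}\Big)^{\eta}.$$
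In particular, this bound holds for each individual sum.
\end{theorem}

\begin{remark}
Let $h$ be fixed and let $C=(N_1N_2)^2$. The barrier {\rm(\ref{Barrier})} is at $C^{1/2}$. Theorem \ref{MainTheorem} gives cancellation from $C^{3/8+\varepsilon}$ when $N_1\asymp N_2$, and from $C^{1/3+\varepsilon}$ when $N_1\asymp N_2^2$. These ranges do not depend on $\theta$.

For $N_2\le N_1^{1/2}$ the range is $X>N_1^{1+\varepsilon}$, just as if $\Phi_2$ were fixed. A statement about the whole family should not hold in any longer range, since $\mathcal F$ typically has about $N_1$ members and each sum is expected to have size $X^{1/2}$.
\end{remark}

We give two applications. The first concerns the L-function of \cite{GHH}. In the present setting it is defined for ${\rm Re}(s)>1$ by
$$L_h(s,\Phi_1,\Phi_2):=\sum_{n\ne0,-h}C_1(n)\overline{C_2(n+h)}\,\big|n(n+h)\big|^{-\frac12s}.$$

\begin{theorem}\label{LTheorem}{\bf (Subconvexity for $L_h(s,\Phi_1,\Phi_2)$)}
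The function $L_h(s,\Phi_1,\Phi_2)$ continues holomorphically to ${\rm Re}(s)>\frac12+\theta$. For $s=\sigma+it$ with $\frac12+\theta+\varepsilon\le\sigma\le1$ we have
$$L_h(s,\Phi_1,\Phi_2)\ll|s|^A\,\mathcal Q^{1-\sigma+\varepsilon}\Big(\frac{\mathcal N}{\mathcal Q}\Big)^{\mu(\sigma)},\qquad \mu(\sigma):=\min\bigg(1-\sigma,\;\frac{\sigma-\frac12-\theta}{2-2\theta}\bigg).$$
\end{theorem}

The spectral method gives $\mathcal Q^{1-\sigma+\varepsilon}$, which for $h=0$ is the convexity bound. When $|h|\le N_1$, Theorem \ref{LTheorem} saves a power of the smaller level throughout the strip $\frac12+\theta<\sigma<1$.

\begin{theorem}\label{SharpTheorem}{\bf (Upper bound for unsmoothed SCS)}
There is an absolute constant $\eta'>0$ such that, for all $h\in\mathbb Z$ and $x\ge\mathcal N$,
$$\sum_{1\le n\le x}C_1(n)\overline{C_2(n+h)}\;\ll\;x^{1+\varepsilon}\Big(\frac{\mathcal N}{x}\Big)^{\eta'}.$$
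\end{theorem}

\begin{remark}
The gain in these theorems is in the levels. For fixed forms they do not improve the known exponents of $x$. We expect cancellation for $x>N_1^{1+\varepsilon}$ whatever the size of $N_2<N_1$, but when $N_2>N_1^{1/2}$ we cannot treat the range $N_1<x<N_1^{1/2}N_2$. The proofs also use the coprimality of the levels in an essential way.
\end{remark}

\section{\large\bf Basic Notation}

Write $e(x)=e^{2\pi ix}$. The value of $\varepsilon>0$ may change from line to line. Put $G={\rm SL}(2,\mathbb R)$, $\Gamma={\rm SL}(2,\mathbb Z)$,
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad \Gamma_\infty=\{\pm n(m):m\in\mathbb Z\}.$$
For $g=n(x)a(y)\kappa$ with $\kappa\in{\rm SO}(2)$, the Haar measure is $dg=y^{-2}\,dx\,dy\,d\kappa$. We write $\rho$ for the action of $G$ on functions by right translation. The elements
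$$E=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad F=\begin{pmatrix}0&0\\1&0\end{pmatrix}$$
act by the derivative of $\rho$, and $D,D_1,D_2$ denote monomials in $E,H,F$. Let $\Omega=\{n(x)a(y)\kappa:|x|\le1,\ \frac12\le y\le2\}$. Sobolev's inequality gives, for every smooth function $f$ on $G$,
\begin{equation}\label{Sobolev}
|f(g)|\ll\sum_{\deg D\le3}\;\int_\Omega|Df(gu)|\,du.
\end{equation}

For a matrix $M$ with singular values $s_j$, we write $\|M\|_1=\sum s_j$ for the trace norm and $\|M\|_2=(\sum s_j^2)^{1/2}$ for the Hilbert--Schmidt norm.

\begin{definition}{\bf (The coset spaces $\mathcal P_1,\mathcal P_2$)}
Put $N=N_1N_2$, $\mathcal P_j=\Gamma_0(N_j)\backslash\Gamma$, $\nu_j=\#\mathcal P_j$ and $\nu=\nu_1\nu_2$. For a primitive row vector $v\in\mathbb Z^2$, let $\gamma_v\in\Gamma$ have bottom row $v$, and let $[v]_j$ be its class in $\mathcal P_j$.
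\end{definition}

We have $\nu\ll N^{1+\varepsilon}$, and
$$[v]_j=[v']_j\iff N_j\mid\det(v,v').$$
Since $(N_1,N_2)=1$, the natural map $\Gamma_0(N)\backslash\Gamma\to\mathcal P_1\times\mathcal P_2$ is a bijection.

\begin{definition}{\bf (The fibre mass $\mathcal M_\varphi$)}
If $|\varphi|$ is a function on $\Gamma_0(q)\backslash G$, define a function on $\Gamma\backslash G$ by
$$\mathcal M_\varphi(g):=\frac1{[\Gamma:\Gamma_0(q)]}\sum_{\gamma\in\Gamma_0(q)\backslash\Gamma}|\varphi(\gamma g)|^2.$$
\end{definition}

If $|\varphi_j|$ is a function on $\Gamma_0(N_j)\backslash G$ for $j=1,2$, then the bijection above gives
\begin{equation}\label{ProductNorm}
\int_{\Gamma_0(N)\backslash G}|\varphi_1\varphi_2|^2\,dg=\nu\int_{\Gamma\backslash G}\mathcal M_{\varphi_1}\mathcal M_{\varphi_2}\,dg.
\end{equation}

\section{\large\bf Overview of the proofs}

As in Blomer and Harcos \cite{BH08}, we use the Kirillov model to write $X^{-1}S_h$ as a horocycle integral
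\begin{equation}\label{Horocycle}
\mathcal I_h(X):=\int_0^1(\varphi_1\overline{\varphi_2})\big(n(x)a(1/X)\big)\,e(hx)\,dx,
\end{equation}
where $\varphi_j$ is a smooth vector of level $N_j$. These vectors are constructed in \S\ref{Vectors}. For $X<N$ the horocycle is not equidistributed in $\Gamma_0(N)\backslash G$. However, we only need to test it against products of a function of level $N_1$ and a function of level $N_2$.

In \S\ref{Averaging} we write $X=YJ$ and average $\varphi_1\overline{\varphi_2}$ over horocycle arcs of length $J$. Local averaging of this kind is a basic device in Venkatesh's work \cite{Ve10}. The resulting function $\Theta$ absorbs the variation of $e(hx)$ along each arc. After this we take absolute values, and the shift plays no further role.

Above a point $g\in\Gamma\backslash G$, the values of $\Theta$ form a matrix $\Theta_g$ with rows indexed by $\mathcal P_1$ and columns by $\mathcal P_2$. We must sum the absolute values of its entries over the edges $([v]_1,[v]_2)$ of a sparse bipartite graph, where $v$ runs over about $Y$ primitive vectors.

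On the spectral side (\S\ref{Spectral}) we bound two norms of $\Theta_g$. Since $\Theta_g$ is an average of matrices of rank one, averaging does not increase its trace norm. The spectral gap shows that averaging does decrease its Hilbert--Schmidt norm. So $\Theta_g$ is spread over many singular directions.

On the geometric side (\S\ref{Geometric}) we show that the graph has few large singular values, by counting its closed paths of length four. Such a path is a quadruple $v_1,v_2,v_3,v_4$ whose consecutive determinants are divisible alternately by $N_1$ and $N_2$. The Pl\"ucker relation reads
$$\det(v_1,v_3)\det(v_2,v_4)=j_1j_3N_1^2+j_2j_4N_2^2,$$
and the divisor bound gives a count of the expected order.

A matrix spread over many directions cannot correlate with a matrix that has few large singular values. This is made precise in \S\ref{Relating}. The idea of playing an upper bound for a trace against a large multiplicity goes back to Sarnak and Xue \cite{SX91}. Fourth moments of singular values also appear in recent work on bilinear forms with Kloosterman sums \cite{BP26}. Here the multiplicity comes from the horocycle flow, and no amplifier is used.

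The three theorems are proved in \S\S\ref{ProofMain}--\ref{ProofSharp}.

\section{\large\bf Test vectors and their fibre mass}\label{Vectors}

In this section $\Phi$ is a Maass cuspidal newform of level $q$ and nebentypus $\chi$, with spectral parameter $|\mathfrak r|\le R$ and Hecke eigenvalues $C(n)$. Let $\pi$ be the corresponding cuspidal representation of ${\rm GL}(2,\mathbb A)$. The following estimate is standard.

\begin{lemma}\label{Moments}{\bf (Moments of Hecke eigenvalues)}
For $\ell=2,4$ we have
$$\sum_{n\ge1}|C(n)|^\ell n^{-1-\varepsilon}\ll q^\varepsilon.$$
\end{lemma}

\begin{proof}
It suffices to treat $\ell=4$. We have $|C(p^j)|\le1$ for $p\mid q$, and $|C(p^j)|\le(j+1)p^{7j/64}$ for $p\nmid q$ by \cite{Ki03}. Hence the series is
$$\ll q^\varepsilon\exp\Big(\sum_{p\nmid q}|C(p)|^4p^{-1-\varepsilon}\Big)\le q^\varepsilon L\big(1+\varepsilon,\Pi\times\widetilde\Pi\big),$$
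where $\Pi=1\boxplus{\rm Ad}\,\pi$ is automorphic by \cite{GJ78}. The last L-value is $\ll q^\varepsilon$ by the theorem of Li \cite{Li10}.
\end{proof}

We recall the facts about Whittaker models that we need. See \cite{JL70}, \cite[\S2]{BH08} and \cite[\S3]{MV10}. Write $d(y)={\rm diag}(y,1)$. A factorizable smooth vector in $\pi$ has an expansion
$$\varphi(g)=\sum_{\xi\in\mathbb Q^\times}\prod_v\mathcal W_v\big(d(\xi)g_v\big).$$
At every place $v$, the integral $\int_{\mathbb Q_v^\times}|\mathcal W_v(d(y))|^2\,d^\times y$ is the square of a norm that is invariant under ${\rm GL}(2,\mathbb Q_v)$. At each prime we take $\mathcal W_p$ to be the newvector with $\mathcal W_p(1)=1$. At the real place, $\mathcal W_\infty(d(y))$ may be prescribed to be any $W\in C_c^\infty(0,\infty)$. We denote the resulting vector by $\varphi_{\Phi,W}$. As a function on $G$ it transforms under $\Gamma_0(q)$ by $\chi$, and
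\begin{equation}\label{Fourier}
\varphi_{\Phi,W}\big(n(x)a(y)\big)=\sum_{m\ge1}\frac{C(m)}{\sqrt m}\,W(my)\,e(mx).
\end{equation}
Moreover $D\varphi_{\Phi,W}=\varphi_{\Phi,DW}$, where
\begin{equation}\label{LieAction}
EW=2\pi iyW,\qquad HW=2yW',\qquad FW=\frac{i}{2\pi}\Big(yW''+\big(\tfrac14+\mathfrak r^2\big)\frac Wy\Big).
\end{equation}

\begin{proposition}\label{Mass}{\bf (The fibre mass is bounded)}
Let $W$ be supported in $[\frac14,4]$ and let $\varphi=\varphi_{\Phi,W}$. Then
$$\sup_{g\in G}\mathcal M_\varphi(g)\ll q^\varepsilon\|W\|_{C^8}^2.$$
\end{proposition}

\begin{proof}
Give $K_p={\rm GL}(2,\mathbb Z_p)$ and $K=\prod_pK_p$ their probability Haar measures. By strong approximation, $\mathcal M_\varphi(g)=\int_K|\varphi(gk)|^2\,dk$. The group $K$ contains $n(\widehat{\mathbb Z})$, and $[0,1)\times\widehat{\mathbb Z}$ is a fundamental domain for $\mathbb Q\backslash\mathbb A$. Parseval's identity therefore gives
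\begin{equation}\label{ConstantTerm}
\int_0^1\mathcal M_\varphi\big(n(x)a(y)\kappa\big)\,dx=\sum_{\xi\in\mathbb Q^\times}m(\xi)\,\big|\mathcal W_\infty\big(d(\xi y)\kappa\big)\big|^2.
\end{equation}
Here $m(\xi)=\prod_pm_p(\xi)$, and $m_p(\xi)=\int_{K_p}|\mathcal W_p(d(\xi)k)|^2\,dk$ depends only on $|\xi|_p$.

If $p\nmid q$, then $m_p(p^j)$ equals $|C(p^j)|^2p^{-j}$ for $j\ge0$ and vanishes for $j<0$. Suppose that $p^\ell\,\|\,q$ with $\ell\ge1$. Every $K_p$-translate of $\mathcal W_p$ is fixed by the principal congruence subgroup of level $p^\ell$, and so by $n(p^\ell\mathbb Z_p)$. It follows that $m_p(p^j)=0$ for $j<-\ell$. By the invariance of the local norm,
$$\sum_{j\in\mathbb Z}m_p(p^j)=\sum_{j\ge0}|C(p^j)|^2p^{-j}\le2.$$
Thus $\sum_jm_p(p^j)p^{-j\varepsilon}\le2p^{\ell\varepsilon}$. Together with Lemma \ref{Moments}, this shows that
$$\sum_{\xi\in\mathbb Q^\times}m(\xi)|\xi|^{-\varepsilon}\ll q^{3\varepsilon}.$$

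At the real place we use $|y|^\varepsilon\le1+y^2$, the fact that $E$ acts by multiplication by $2\pi iy$, and the invariance of the norm. Uniformly in $\kappa\in{\rm SO}(2)$, this gives
$$\int_{\mathbb R^\times}\big|\mathcal W_\infty(d(y)\kappa)\big|^2|y|^\varepsilon\,d^\times y\ll\sum_{\deg D\le1}\int_0^\infty|DW(y)|^2\,\frac{dy}y\ll\|W\|_{C^2}^2.$$
Integrating (\ref{ConstantTerm}) and renaming $\varepsilon$ on the right, we obtain
\begin{equation}\label{CuspMass}
\int_0^\infty\!\!\int_0^1\mathcal M_\varphi\big(n(x)a(y)\kappa\big)\,dx\;y^\varepsilon\,\frac{dy}y\ll q^\varepsilon\|W\|_{C^2}^2.
\end{equation}

Since $\mathcal M_\varphi$ is $\Gamma$-invariant, it suffices to bound it at $g=n(x_0)a(y_0)\kappa_0$ with $y_0\ge\frac12$. The elements $n(x)a(y)\kappa$ of $g\Omega$ have $x-x_0\ll y_0$ and $y\asymp y_0$. By (\ref{Sobolev}), Cauchy--Schwarz and periodicity in $x$,
$$\mathcal M_\varphi(g)\ll\sum_{\deg D\le3}\int_{g\Omega}\mathcal M_{D\varphi}\ll\sum_{\deg D\le3}\int_{{\rm SO}(2)}\int_{y\asymp y_0}\int_0^1\mathcal M_{D\varphi}\big(n(x)a(y)\kappa\big)\,dx\,\frac{dy}y\,d\kappa.$$
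Now apply (\ref{CuspMass}) to each $DW$, and use (\ref{LieAction}).
\end{proof}

\begin{definition}{\bf (The spaces $\mathcal V_1,\mathcal V_2$)}
Let $W$ range over the smooth functions supported in $[\frac14,4]$. Let $\mathcal V_1$ be the span of the $\varphi_{\Phi_1,W}$ with $\Phi_1\in\mathcal F$, and let $\mathcal V_2$ be the space of the $\varphi_{\Phi_2,W}$.
\end{definition}

Both spaces are stable under $E,H,F$. For $\varphi_j\in\mathcal V_j$, the product $\varphi_1\overline{\varphi_2}$ is a smooth vector in $L^2(\Gamma_0(N)\backslash G,\chi_1\overline{\chi_2})$. It is orthogonal to all $G$-invariant vectors. Indeed, such vectors exist only when $\chi_1\overline{\chi_2}$ is trivial, and then they are constant. As $N_1\ne N_2$, the vectors $\varphi_1,\varphi_2$ come from different cuspidal representations, so $\varphi_1\overline{\varphi_2}$ has integral zero.

\section{\large\bf Averaging along the horocycle}\label{Averaging}

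From here to the end of \S\ref{Relating}, fix $\varphi_j\in\mathcal V_j$ and real numbers $X,Y$ with
\begin{equation}\label{YRange}
\max(N_1,|h|)\le Y\le X.
\end{equation}
Put $J=X/Y$ and $b_t=n(t)a(1/J)=a(1/J)n(Jt)$. Note that $N\le Y^2$, so a factor $N^\varepsilon$ can be absorbed into $Y^\varepsilon$.

\begin{definition}{\bf (Local averages)}
For $\omega\in C_c^\infty(-1,1)$ and a smooth function $\Psi$ on $G$, put
$$\Theta[\omega,\Psi](g):=\int_{-1}^1\omega(t)\,\Psi(gb_t)\,dt.$$
We call $\Theta[\omega,\Psi]$ admissible if $\|\omega\|_\infty\ll1$ and $\Psi=D_1\varphi_1\cdot\overline{D_2\varphi_2}$ with $\deg D_1,\deg D_2\le3$.
\end{definition}

The next lemma shows that differentiating a local average costs no power of $J$.

\begin{lemma}\label{Derivatives}
If $\|\omega\|_{C^3}\ll1$ and $\deg D\le3$, then $D\Theta[\omega,\varphi_1\overline{\varphi_2}]$ is a sum of $\mathcal O(1)$ admissible functions.
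\end{lemma}

\begin{proof}
For $Z$ in the Lie algebra,
$$Z\Theta[\omega,\Psi]=\int_{-1}^1\omega(t)\,\rho(b_t)\big({\rm Ad}(b_t^{-1})Z\big)\Psi\,dt.$$
The map ${\rm Ad}(b_t^{-1})$ sends
$$E\mapsto JE,\qquad H\mapsto H+2tJE,\qquad F\mapsto J^{-1}F-tH-t^2JE.$$
Also $\rho(b_t)JE\Psi=\frac d{dt}\rho(b_t)\Psi$. Integrating by parts, we get
\begin{align*}
E\Theta[\omega,\Psi]&=-\Theta[\omega',\Psi],\\
H\Theta[\omega,\Psi]&=-\Theta[(2t\omega)',\Psi]+\Theta[\omega,H\Psi],\\
F\Theta[\omega,\Psi]&=\Theta[(t^2\omega)',\Psi]-\Theta[t\omega,H\Psi]+\Theta[J^{-1}\omega,F\Psi].
\end{align*}
Since $J\ge1$, the lemma follows by iterating these identities and applying the Leibniz rule.
\end{proof}

\begin{definition}{\bf (The set $\mathcal E(g)$)}
For $g\in G$, let $\mathcal E(g)$ be the set of primitive row vectors $v\in\mathbb Z^2$, taken up to sign, such that $|vg|^2\le2Y$. Here $|\cdot|$ is the Euclidean norm.
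\end{definition}

\begin{proposition}\label{Unfolding}{\bf (Reduction to a sum over primitive vectors)}
The integral {\rm(\ref{Horocycle})} satisfies
$$\mathcal I_h(X)\ll\frac1Y\sum_\Theta\;\int_{\Gamma\backslash G}\;\sum_{v\in\mathcal E(g)}\big|\Theta(\gamma_vg)\big|\,dg,$$
where $\Theta$ runs over $\mathcal O(1)$ admissible functions.
\end{proposition}

\begin{proof}
Fix $\omega_0\in C_c^\infty(-1,1)$ with integral $1$. Put $\omega(t)=\omega_0(t)e(ht/Y)$ and $\Theta_0=\Theta[\omega,\varphi_1\overline{\varphi_2}]$. Since $|h|\le Y$, we have $\|\omega\|_{C^3}\ll1$. The integrand of (\ref{Horocycle}) has period $1$, and
$$n(x+t/Y)\,a(1/X)=n(x)\,a(1/Y)\,b_t.$$
Replacing $x$ by $x+t/Y$ and integrating against $\omega_0(t)$, we find that
$$\mathcal I_h(X)=\int_0^1\Theta_0\big(n(x)a(1/Y)\big)\,e(hx)\,dx.$$

By (\ref{Sobolev}) and Lemma \ref{Derivatives}, it suffices to bound
$$\int_0^1\!\!\int_\Omega\big|\Theta\big(n(x)a(1/Y)u\big)\big|\,du\,dx$$
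for admissible $\Theta$. For $u=n(x')a(y')\kappa$ we have $n(x)a(1/Y)u=n(x+x'/Y)a(y'/Y)\kappa$. By periodicity and the substitution $y=y'/Y$, the last integral is
$$\ll\frac1Y\int_{{\rm SO}(2)}\int_{1/(2Y)}^\infty\int_0^1\big|\Theta\big(n(x)a(y)\kappa\big)\big|\,dx\,\frac{dy}{y^2}\,d\kappa.$$
Up to a constant factor, this is an integral over the part of $\Gamma_\infty\backslash G$ where ${\rm Im}(g\cdot i)\ge1/(2Y)$. Fold it onto $\Gamma\backslash G$ and use ${\rm Im}(\gamma_vg\cdot i)=|vg|^{-2}$.
\end{proof}

\section{\large\bf The spectral side}\label{Spectral}

We use the spectral gap through the decay of matrix coefficients (see \cite{CHH88}, \cite[\S9.1]{Ve10}, \cite[\S2.5]{MV10}). There is an absolute constant $k$ with the following property. If $\Psi$ is a smooth vector in $L^2(\Gamma_0(N)\backslash G,\chi_1\overline{\chi_2})$ orthogonal to the invariant vectors, then for all $t\in\mathbb R$
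\begin{equation}\label{Mixing}
\big\langle\rho(n(t))\Psi,\Psi\big\rangle\ll(1+|t|)^{-2\beta+\varepsilon}\sum_{\deg D\le k}\|D\Psi\|^2.
\end{equation}
The implied constant does not depend on $N$ or on the character. Define $\mathcal S\ge0$ by
\begin{equation}\label{DefS}
\mathcal S^2:=\sum_{\deg D_1,\,\deg D_2\le k+3}\;\int_{\Gamma\backslash G}\mathcal M_{D_1\varphi_1}\mathcal M_{D_2\varphi_2}\,dg.
\end{equation}

\begin{definition}{\bf (The matrix $\Theta_g$)}
Choose representatives $\sigma_x\in\Gamma$ for $x\in\mathcal P_1$ and $\tau_y\in\Gamma$ for $y\in\mathcal P_2$. For an admissible function $\Theta=\Theta[\omega,\psi_1\overline{\psi_2}]$, with $\psi_j=D_j\varphi_j$, and for $g\in G$, define a $\mathcal P_1\times\mathcal P_2$ matrix by
$$\Theta_g(x,y):=\int_{-1}^1\omega(t)\,\psi_1(\sigma_xgb_t)\,\overline{\psi_2(\tau_ygb_t)}\,dt.$$
\end{definition}

The automorphy factors of $\psi_1,\psi_2$ have absolute value $1$ and do not depend on $t$. So if $\gamma\in\Gamma$ has image $(x,y)$ in $\mathcal P_1\times\mathcal P_2$, then
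\begin{equation}\label{Entries}
|\Theta(\gamma g)|=|\Theta_g(x,y)|.
\end{equation}
For the same reason, the singular values of $\Theta_g$ depend only on $\Gamma g$.

\begin{proposition}\label{Norms}{\bf (Two norms of $\Theta_g$)}
For admissible $\Theta$ we have
$$\int_{\Gamma\backslash G}\|\Theta_g\|_1^2\,dg\ll\nu\,\mathcal S^2,\qquad\int_{\Gamma\backslash G}\|\Theta_g\|_2^2\,dg\ll\nu\,\mathcal S^2J^{-2\beta+\varepsilon}.$$
\end{proposition}

\begin{proof}
The matrix with entries $\psi_1(\sigma_xg)\overline{\psi_2(\tau_yg)}$ has rank at most one, and its trace norm is $(\nu\mathcal M_{\psi_1}(g)\mathcal M_{\psi_2}(g))^{1/2}$. By the triangle inequality and Cauchy--Schwarz,
$$\|\Theta_g\|_1^2\ll\nu\int_{-1}^1\mathcal M_{\psi_1}(gb_t)\,\mathcal M_{\psi_2}(gb_t)\,dt.$$
The first bound follows because the measure on $\Gamma\backslash G$ is right invariant.

Now put $\Psi=\psi_1\overline{\psi_2}$. By (\ref{Entries}), the second integral equals $\|\Theta\|^2$, the norm being taken on $\Gamma_0(N)\backslash G$. We have
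$$\Theta=\rho\big(a(1/J)\big)\int_{-1}^1\omega(t)\,\rho\big(n(Jt)\big)\Psi\,dt.$$
By (\ref{ProductNorm}) and the Leibniz rule, $\|D\Psi\|^2\ll\nu\mathcal S^2$ for $\deg D\le k$. So (\ref{Mixing}) gives
$$\|\Theta\|^2\ll\nu\,\mathcal S^2\int_{-1}^1\int_{-1}^1\big(1+J|t-t'|\big)^{-2\beta+\varepsilon}\,dt\,dt'\ll\nu\,\mathcal S^2J^{-2\beta+\varepsilon},$$
since $2\beta\le1$.
\end{proof}

\section{\large\bf The geometric side}\label{Geometric}

We regard $v\in\mathcal E(g)$ as an edge joining $[v]_1\in\mathcal P_1$ to $[v]_2\in\mathcal P_2$. The first lemma bounds the degrees in this graph, uniformly in $g$.

\begin{lemma}\label{Degree}
Let $q\ge1$ and $\mathcal A\subset\mathcal E(g)$. Suppose that $q\mid\det(v,v')$ for all $v,v'\in\mathcal A$. Then $\#\mathcal A\le\max(1,2\pi Y/q)$. In particular, $\#\mathcal E(g)\le2\pi Y$.
\end{lemma}

\begin{proof}
Suppose that $\#\mathcal A\ge2$. The points $\pm vg$ with $v\in\mathcal A$ have distinct arguments, because the vectors $v$ are primitive. Order them by argument. Two consecutive points are not proportional, so with the origin they span a triangle of area at least $q/2$. These $2\,\#\mathcal A$ triangles have disjoint interiors and lie in a disc of area $2\pi Y$.
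\end{proof}

\begin{definition}{\bf (The number of quadrilaterals)}
Let $\mathcal C(g)$ be the number of $(v_1,v_2,v_3,v_4)\in\mathcal E(g)^4$ such that $v_1\ne v_2$, $v_3\ne v_4$ and
$$[v_1]_1=[v_2]_1,\qquad[v_2]_2=[v_3]_2,\qquad[v_3]_1=[v_4]_1,\qquad[v_4]_2=[v_1]_2.$$
\end{definition}

\begin{proposition}\label{Cycles}{\bf (Counting quadrilaterals)}
We have
$$\boxed{\;\int_{\Gamma\backslash G}\mathcal C(g)\,dg\;\ll\;Y^\varepsilon\Big(\frac{Y^2}{N_1}+\frac{Y^4}{N_1^2N_2^2}\Big).\;}$$
\end{proposition}

\begin{proof}
Choose signs for the four vectors and put $p_{ij}=\det(v_i,v_j)=\det(v_ig,v_jg)$. Then $|p_{ij}|\le2Y$. The numbers $p_{12},p_{34}$ are nonzero multiples of $N_1$, and $p_{23},p_{14}$ are multiples of $N_2$. They satisfy the Pl\"ucker relation
\begin{equation}\label{Plucker}
p_{13}\,p_{24}=p_{12}\,p_{34}+p_{14}\,p_{23}.
\end{equation}

\vskip5pt\noindent
\underline{{\bf Case 1:} $p_{13}p_{24}=0$.}
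\vskip5pt

Suppose that $p_{13}=0$, so that $v_3=\pm v_1$. Then $p_{12}$ and $p_{14}$ are nonzero multiples of both $N_1$ and $N_2$, and hence of $N$. By Lemma \ref{Degree} there are $\mathcal O(Y)$ choices for $v_1$, and then $\mathcal O(Y/N)$ choices for each of $v_2,v_4$. The case $p_{24}=0$ is the same. So Case 1 contributes $\mathcal O(Y^3/N^2)$ for every $g$, which is acceptable.

\vskip5pt\noindent
\underline{{\bf Case 2:} $p_{13}p_{24}\ne0$.}
\vskip5pt

Let $M$ be the $4\times2$ integer matrix with rows $v_1,\dots,v_4$. It has rank two. The group $\Gamma$ acts freely on such matrices by right multiplication, and it preserves the vector $\mathbf p=(p_{ij})_{i<j}$. By unfolding, the contribution of Case 2 is
\begin{equation}\label{OrbitSum}
\ll\sum_{M\bmod\Gamma}{\rm vol}\big\{g\in G:\ |v_ig|^2\le2Y\ \text{ for }1\le i\le4\big\}.
\end{equation}

We first bound the volume. Let $|\mathbf p|=\max|p_{ij}|$, and choose two rows of $M$ whose determinant is $\pm|\mathbf p|$. In a suitable order they form a matrix $|\mathbf p|^{1/2}g_0$ with $g_0\in G$. The squares of the entries of $g_0g$ then have sum at most $4Y/|\mathbf p|$. So the volume in (\ref{OrbitSum}) is $\ll Y/|\mathbf p|$.

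Next we count the orbits with a given $\mathbf p$. The vector $\mathbf p$ determines the oriented plane in $\mathbb Q^4$ spanned by the columns of $M$. Let $\Lambda$ be the intersection of this plane with $\mathbb Z^4$. The columns of $M$ form an oriented basis of a sublattice of $\Lambda$ of index $d=\gcd(p_{ij})$, and this sublattice determines the orbit of $M$. So there are at most $\sum_{c\mid d}c\ll d^{1+\varepsilon}$ orbits.

It remains to count the vectors $\mathbf p$ with a given $d$ and with $P\le|\mathbf p|<2P$, where $P\le2Y$ is a power of $2$. Put $d_j=(d,N_j)$. Since $N_1,N_2$ are coprime, we can write $d=d_1d_2d_3$ with $d_3$ an integer. Then $p_{12},p_{34}$ are nonzero multiples of $N_1d_2d_3$, and $p_{23},p_{14}$ are multiples of $N_2d_1d_3$. Once these four numbers are chosen, (\ref{Plucker}) determines the nonzero integer $p_{13}p_{24}$. By the divisor bound there are $\mathcal O(Y^\varepsilon)$ choices for $(p_{13},p_{24})$. So the number of such $\mathbf p$ is
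$$\ll Y^\varepsilon\Big(\frac{P}{N_1d_2d_3}\Big)^2\bigg(1+\Big(\frac P{N_2d_1d_3}\Big)^2\bigg).$$
We multiply by $d^{1+\varepsilon}Y/P$ and sum. This shows that (\ref{OrbitSum}) is
$$\ll Y^\varepsilon\sum_{P}\;\sum_{d_1\mid N_1}\sum_{d_2\mid N_2}\sum_{d_3\le2Y}\bigg(\frac{YP\,d_1}{N_1^2\,d_2d_3}+\frac{YP^3}{N_1^2N_2^2\,d_1d_2d_3^3}\bigg)\ll Y^\varepsilon\Big(\frac{Y^2}{N_1}+\frac{Y^4}{N_1^2N_2^2}\Big),$$
as claimed.
\end{proof}

\section{\large\bf Relating $\mathcal I_h(X)$ to the spectral and geometric sides}\label{Relating}

The two sides are joined by an inequality for matrices.

\begin{lemma}\label{Matrix}
Let $M,T$ be complex matrices of the same size. Suppose that $M^*M=B_0+B$, where $B_0$ has operator norm at most $\Delta$. Then
$$\big|{\rm tr}(M^*T)\big|\le\Delta^{\frac12}\|T\|_1+\big(\|B\|_2\,\|T\|_1\,\|T\|_2\big)^{\frac12}.$$
\end{lemma}

\begin{proof}
Let $T=\sum_js_ju_jw_j^*$ be a singular value decomposition, with $(u_j)$ and $(w_j)$ orthonormal. Put $r_j=|w_j^*Bw_j|$. Then $\sum_jr_j^2\le\|B\|_2^2$ and $|Mw_j|^2\le\Delta+r_j$. Hence
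$$\big|{\rm tr}(M^*T)\big|\le\sum_js_j|Mw_j|\le\Delta^{\frac12}\sum_js_j+\sum_js_jr_j^{\frac12}.$$
By Cauchy--Schwarz the last sum is at most $(\sum s_j)^{1/2}(\sum s_jr_j)^{1/2}$, and $\sum s_jr_j\le\|T\|_2\|B\|_2$.
\end{proof}

\begin{proposition}\label{HorocycleBound}{\bf (Bounds for the horocycle integral)}
Assume {\rm(\ref{YRange})}, and let $\mathcal S$ be given by {\rm(\ref{DefS})}. Then
\begin{equation}\label{NewBound}
\mathcal I_h(X)\ll X^\varepsilon\mathcal S\,\bigg\{\Big(\frac{N_1}Y\Big)^{\frac12}+\Big(1+\frac{N_1N_2^2}{Y^2}\Big)^{\frac14}\Big(\frac YX\Big)^{\frac\beta2}\bigg\}
\end{equation}
and
\begin{equation}\label{OldBound}
\mathcal I_h(X)\ll X^\varepsilon\mathcal S\,\Big(1+\frac{N_1N_2}Y\Big)^{\frac12}\Big(\frac YX\Big)^{\beta}.
\end{equation}
\end{proposition}

The second bound is the one given by the usual spectral argument. It is trivial for $X\le N_1N_2$, and we need it only for Theorem \ref{LTheorem}.

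\begin{proof}
We start from Proposition \ref{Unfolding}. Fix an admissible $\Theta$ and $g\in G$. For $v\in\mathcal E(g)$, choose $z_v\in\mathbb C$ with $|z_v|=1$ and $\overline{z_v}\,\Theta_g([v]_1,[v]_2)\ge0$. Define a $\mathcal P_1\times\mathcal P_2$ matrix by
$$M(x,y)=\sum_{\substack{v\in\mathcal E(g)\\ [v]_1=x,\ [v]_2=y}}z_v.$$
By (\ref{Entries}),
$$\sum_{v\in\mathcal E(g)}\big|\Theta(\gamma_vg)\big|={\rm tr}(M^*\Theta_g).$$
The $(y,y')$ entry of $M^*M$ is the sum of $\overline{z_v}z_{v'}$ over all $v,v'\in\mathcal E(g)$ with
$$[v]_1=[v']_1,\qquad[v]_2=y,\qquad[v']_2=y'.$$
Let $B_0$ collect the terms with $v=v'$, and let $B$ collect the rest. Then $B_0$ is diagonal, and its entries are $\ll Y/N_2$ by Lemma \ref{Degree}. Expanding the squares of the entries of $B$ and taking absolute values gives $\|B\|_2^2\le\mathcal C(g)$. So Lemma \ref{Matrix} yields
$$\sum_{v\in\mathcal E(g)}\big|\Theta(\gamma_vg)\big|\ll\Big(\frac Y{N_2}\Big)^{\frac12}\|\Theta_g\|_1+\mathcal C(g)^{\frac14}\,\|\Theta_g\|_1^{\frac12}\,\|\Theta_g\|_2^{\frac12}.$$

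We integrate over $\Gamma\backslash G$, which has finite volume. By H\"older's inequality and Propositions \ref{Norms} and \ref{Cycles},
$$\mathcal I_h(X)\ll X^\varepsilon\,\frac{\nu^{\frac12}\mathcal S}{Y}\bigg\{\Big(\frac Y{N_2}\Big)^{\frac12}+\Big(\frac{Y^2}{N_1}+\frac{Y^4}{N_1^2N_2^2}\Big)^{\frac14}J^{-\frac\beta2}\bigg\}.$$
Since $\nu\ll(N_1N_2)^{1+\varepsilon}$ and $J=X/Y$, this is (\ref{NewBound}).

For (\ref{OldBound}) we use instead $|{\rm tr}(M^*\Theta_g)|\le\|M\|_2\|\Theta_g\|_2$. The quantity $\|M\|_2^2$ is at most the number of pairs $v,v'\in\mathcal E(g)$ with $N\mid\det(v,v')$. By Lemma \ref{Degree} this is $\ll Y(1+Y/N)$. Now apply Cauchy--Schwarz and the second bound of Proposition \ref{Norms}.
\end{proof}

\section{\large\bf Proof of Theorem \ref{MainTheorem}}\label{ProofMain}

\begin{proof}
By duality it suffices to bound
$$S:=\sum_{\Phi_1\in\mathcal F}c(\Phi_1)\,S_h(X,w;\Phi_1,\Phi_2)$$
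for arbitrary complex coefficients with $\sum|c(\Phi_1)|^2=1$.

\vskip8pt\noindent
\underline{\bf Step 1: Choosing the test vectors.}
\vskip5pt

Put $W_1(y)=y^{1/2}w(y)$. Fix a real smooth function $W_2$ supported in $[\frac14,4]$, with $W_2(y)=y^{1/2}$ on $[\frac12,3]$. Let
$$\varphi_1=\sum_{\Phi_1\in\mathcal F}c(\Phi_1)\,\varphi_{\Phi_1,W_1},\qquad\varphi_2=\varphi_{\Phi_2,W_2}.$$
Since $X\ge2|h|$, we have $(n+h)/X\in[\frac12,3]$ whenever $w(n/X)\ne0$. Inserting (\ref{Fourier}) into (\ref{Horocycle}) therefore gives
$$S=X\,\mathcal I_h(X).$$

Vectors attached to different members of $\mathcal F$ are orthogonal on $\Gamma_0(N_1)\backslash G$. Hence
$$\int_{\Gamma\backslash G}\mathcal M_{D_1\varphi_1}\,dg=\sum_{\Phi_1\in\mathcal F}|c(\Phi_1)|^2\int_{\Gamma\backslash G}\mathcal M_{D_1\varphi_{\Phi_1,W_1}}\,dg.$$
We apply Proposition \ref{Mass} to each integrand on the right, and also to the factor $\mathcal M_{D_2\varphi_2}$ in (\ref{DefS}). In view of (\ref{LieAction}), this gives
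$$\mathcal S\ll N^\varepsilon\|w\|_{C^A},\qquad A=2k+14.$$

\vskip8pt\noindent
\underline{\bf Step 2: Choosing $Y$.}
\vskip5pt

For any $Y$ with $\mathcal N\le Y\le X$, condition (\ref{YRange}) holds and $N_1N_2^2\le Y^2$. So (\ref{NewBound}) gives
$$S\ll\|w\|_{C^A}\,X^{1+\varepsilon}\bigg\{\Big(\frac{\mathcal N}Y\Big)^{\frac12}+\Big(\frac YX\Big)^{\frac\beta2}\bigg\}.$$
We take $Y=\mathcal N^{\frac1{1+\beta}}X^{\frac\beta{1+\beta}}$. Then both terms in braces equal $(\mathcal N/X)^\eta$.
\end{proof}

The same test vectors also give
\begin{equation}\label{Convexity}
S_h(X,w;\Phi_1,\Phi_2)\ll\|w\|_{C^A}\,X^{1+\varepsilon}\Big(\frac{\mathcal Q}X\Big)^{\beta}\qquad(X\ge2\mathcal N).
\end{equation}
For $X\ge\mathcal Q$ this follows from (\ref{OldBound}) with $Y=\mathcal Q$. For $X<\mathcal Q$ it is weaker than Theorem \ref{MainTheorem}.

\section{\large\bf Proof of Theorem \ref{LTheorem}}\label{ProofL}

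\begin{proof}
Since $C_j(-m)=\pm C_j(m)$, the terms of $L_h$ with $n<0$ are, up to a fixed sign, the terms of $L_{-h}$ with $n>0$. So it suffices to treat $n>0$. Fix a smooth $w\ge0$ supported in $[1,2]$ such that $\sum_Xw(y/X)=1$ for $y>0$, where $X$ runs over the integral powers of $\sqrt2$. We split the series accordingly.

The pieces with $X<2\mathcal N$ form a Dirichlet polynomial. For $\frac12\le\sigma\le1$, Cauchy--Schwarz and Lemma \ref{Moments} bound it by
$$\prod_{j=1,2}\bigg(\sum_{0<|m|\le5\mathcal N}|C_j(m)|^2|m|^{-\sigma}\bigg)^{\frac12}\ll\mathcal N^{1-\sigma+\varepsilon}.$$
This is acceptable, because $\mu(\sigma)\le1-\sigma$ and $\mathcal N\le\mathcal Q$.

A piece with $X\ge2\mathcal N$ equals $X^{-s}S_h(X,w_s;\Phi_1,\Phi_2)$, where
$$w_s(y)=w(y)\big(y(y+h/X)\big)^{-\frac12s}.$$
For $\frac12\le\sigma\le2$ we have $\|w_s\|_{C^A}\ll|s|^A$. Let $\delta>0$ be small in terms of $\varepsilon$. By Theorem \ref{MainTheorem} and (\ref{Convexity}), this piece is
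\begin{equation}\label{Piece}
\ll|s|^AX^{1-\sigma+\delta}\,U(X),\qquad U(X):=\min\bigg\{\Big(\frac{\mathcal N}X\Big)^\eta,\;\Big(\frac{\mathcal Q}X\Big)^\beta\bigg\}.
\end{equation}
As $\delta$ is arbitrary, the sum over $X$ converges locally uniformly for $\sigma>1-\beta=\frac12+\theta$. This gives the holomorphic continuation.

We claim that for $1-\beta\le\sigma'\le1$,
\begin{equation}\label{Interpolation}
U(X)\le\Big(\frac{\mathcal Q}X\Big)^{1-\sigma'}\Big(\frac{\mathcal N}{\mathcal Q}\Big)^{\mu(\sigma')}.
\end{equation}
Note that $\eta/(\beta-\eta)=1/(2-2\theta)$, so the two expressions in the definition of $\mu$ agree at $1-\eta$. If $1-\sigma'\le\eta$, then $\mu(\sigma')=1-\sigma'$, and (\ref{Interpolation}) follows from $U(X)\le(\mathcal N/X)^\eta$. Otherwise, write $1-\sigma'=\alpha\eta+(1-\alpha)\beta$ with $0\le\alpha\le1$. Then $\mu(\sigma')=\alpha\eta$, and (\ref{Interpolation}) follows by bounding the minimum by the geometric mean with weights $\alpha$ and $1-\alpha$.

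Finally, insert (\ref{Interpolation}) with $\sigma'=\sigma-2\delta$ into (\ref{Piece}). The remaining power of $X$ is $X^{-\delta}$, which is summable. Since $|\mu(\sigma')-\mu(\sigma)|\le2\delta$, the total is
$$\ll|s|^A\,\mathcal Q^{1-\sigma+4\delta}\Big(\frac{\mathcal N}{\mathcal Q}\Big)^{\mu(\sigma)}.$$
Taking $\delta=\varepsilon/4$ completes the proof.
\end{proof}

\section{\large\bf Proof of Theorem \ref{SharpTheorem}}\label{ProofSharp}

\begin{proof}
Put $\eta'=\eta/(2A+1)$. Let $X\ge2\mathcal N$ and $\Delta=\frac14(\mathcal N/X)^{2\eta'}$, so that $\Delta X\gg1$. Choose a smooth $w$ with $0\le w\le1$, supported in $[1,2]$, equal to $1$ on $[1+\Delta,2-\Delta]$, and with $\|w\|_{C^A}\ll\Delta^{-A}$.

The weight $w(n/X)$ differs from the indicator function of $X<n\le2X$ at $\mathcal O(\Delta X)$ integers. By H\"older's inequality and the case $\ell=4$ of Lemma \ref{Moments}, these integers contribute $\ll(\Delta X)^{\frac12}X^{\frac12+\varepsilon}$. Theorem \ref{MainTheorem} now gives
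$$\sum_{X<n\le2X}C_1(n)\overline{C_2(n+h)}\ll X^{1+\varepsilon}\bigg\{\Delta^{\frac12}+\Delta^{-A}\Big(\frac{\mathcal N}X\Big)^\eta\bigg\}\ll X^{1+\varepsilon}\Big(\frac{\mathcal N}X\Big)^{\eta'}.$$
We sum this over those $X=x/2,\,x/4,\dots$ which are at least $2\mathcal N$. The remaining terms have $n\le4\mathcal N$. By Cauchy--Schwarz and Lemma \ref{Moments}, they contribute $\ll\mathcal N^{1+\varepsilon}\le x^{1+\varepsilon}(\mathcal N/x)^{\eta'}$.
\end{proof}

\end{document}
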